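\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{definition}
\newtheorem{exam}{Example}
\newcommand{\R}{{\mathbb R}}
\newcommand{\w}{\omega}
\newcommand{\A}{{\mathcal A}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\SSS}{{\mathcal S}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Hess}{\operatorname{Hess}}

\begin{document}
\title[The inverse problem for sub-Riemannian geodesics]{The Inverse Problem for Sub-Riemannian Geodesics in Any Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Ivey determined which families of contact curves on a three-manifold are the geodesics of a sub-Riemannian metric. We answer the same question for every bracket-generating distribution. A metric exists exactly when an algebraic positivity condition holds, a linear system of finite type has a positive solution, and one such solution passes an explicit test. We also find how two metrics with the same geodesics are related: near every point they are warped products over a pair of geodesically equivalent Riemannian metrics. This proves the generalized Levi-Civita conjecture of Jean, Maslovskaya and Zelenko, which was known for distributions of step two.
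\end{abstract}
\maketitle

\section*{Introduction}
Let $D$ be a smooth bracket-generating distribution of rank $m\ge2$ on a connected $n$-manifold $M$. Given a family of unparametrized curves tangent to $D$, we ask whether they are the geodesics of a metric on $D$, and if so, of which metrics. No assumption is made on the step or the growth vector of $D$.

For contact three-manifolds, Ivey \cite{ivey} answered both questions, building on the work of Fels \cite{fels} on fourth-order ODE. The curves must be variational and definite, two more invariants $W_2$ and $G_1-2W_0$ must vanish, and the metric is then unique up to a constant. For $D=TM$, existence is governed by a linear system of finite type \cite{EM,BDE}. Theorem \ref{exist} below gives a criterion for arbitrary $D$. As a by-product we describe all the geometries with $W_2=0$, including the examples that Ivey asked for.

For $D=TM$ the second question goes back to Levi-Civita \cite{LC}. Jean, Maslovskaya and Zelenko \cite{JMZ} conjectured that his normal form holds for every $D$, near points where the eigenvalues of one metric relative to the other do not bifurcate, and they proved this for nilpotent approximations. The conjecture was known for contact and even-contact distributions \cite{Z}, and Sinkule and Zelenko \cite{SZ} recently proved it for all distributions of step two; see also \cite{LZ}. In higher step even the conformal case was known only under additional hypotheses \cite{JMZ2}. Theorem \ref{LCthm} proves the conjecture in full. Theorem \ref{warp} goes beyond it by removing the hypothesis on the eigenvalues.

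We use the Jacobi curves of \cite{AZ,ZL}, the description of variational equations by closed two-forms \cite{AT,fels}, and the idea of Matveev and Topalov \cite{MT} that comparing two invariant symplectic forms produces first integrals.

\section{Horizontal Path Geometries}
A metric $g$ on $D$ has a norm $F$ and a Hamiltonian $H(p)=\frac12\bigl|p|_D\bigr|^2$ on $T^*M$. Its normal geodesics are the projections of the Hamiltonian orbits in $U_g=\{H=\frac12\}$. This manifold has dimension $2n-1$ and connected fibres $S^{m-1}\times\R^{n-m}$. To pose the inverse problem we retain only the projection and the orbits.

Let $\rho:P\to M$ be a surjective submersion with $\dim P=2n-1$, and let $X$ be a vector field on $P$ such that $v=\rho_*X$ is nowhere zero. Only the oriented direction of $X$ will matter. Arcs of its integral curves are called \emph{paths}. Put $V=\ker\rho_*$ and $W=TP/\R X$, and regard $V$ as a subbundle of $W$. For a vector field $Y$, the projection $\rho_*Y$ is a vector-valued function on each fibre of $\rho$. If $Z$ is vertical, then $\rho_*[Z,Y]=Z(\rho_*Y)$, and in particular $\rho_*[X,Z]=-Zv$.

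The formula $\nabla Y=[X,Y]$ differentiates sections of $W$ along paths. The parallel sections along a path $\gamma$ form a vector space $W_\gamma$ of dimension $2n-2$, which we identify with each fibre of $W$ along $\gamma$. Then $\nabla$ becomes $d/dt$, and $V$ becomes a curve $\Lambda(t)$ of $(n-1)$-planes in $W_\gamma$, the \emph{Jacobi curve}. Let $\Lambda^j(t)$ be the span of the derivatives of order at most $j$ of sections of $\Lambda$.

\begin{defn}
$(P,X,\rho)$ is a \emph{path geometry} on $(M,D)$ if
\begin{enumerate}
\item[(i)] $v$ and the vectors $Zv$, for $Z\in V$, span $D$ at each point, so that $\Lambda^1/\Lambda=D/v$;
\item[(ii)] at each point, $\Lambda^j=W_\gamma$ for large $j$;
\item[(iii)] no nonzero vector of $W_\gamma$ lies in $\Lambda(t)$ for all $t$ in an interval.
\end{enumerate}
A metric $g$ is \emph{compatible} with $P$ if every path projects to a reparametrized normal geodesic of $g$. If such a metric exists, $P$ is \emph{metrizable}.
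\end{defn}

Condition (i) says that $[v]:P\to\mathbb P(D)$ is a submersion. Condition (ii) excludes abnormal curves, which say nothing about a metric. Condition (iii) excludes redundant parameters in the family.

\begin{exam}
A contact path geometry in the sense of \cite{ivey} is locally a fourth-order ODE for $y(x)$, with $M$ the space of 1-jets. Here $W_\gamma$ is the solution space of the linearized equation, and $\Lambda(t)$ consists of the solutions with a double zero at $t$. All three conditions hold.
\end{exam}

\begin{exam}\label{Pg}
The Hamiltonian field on $U_g$ satisfies (i). The covectors at which (ii) holds are called \emph{ample}. They form an open set $P_g$ that is dense in every fibre, and their geodesics are not abnormal (\cite{ABR}; see \cite[\S2.3]{JMZ}). Since $\Lambda(t)$ is Lagrangian, a vector as in (iii) would be symplectically orthogonal to every $\Lambda^j$. So $P_g$ is a path geometry. Any metric with the same unparametrized geodesics as $g$ is compatible with $P_g$.
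\end{exam}

A \emph{Lagrangian} is a smooth function $G$ on $D\setminus0$, positively homogeneous of degree one. We call $P$ \emph{extremal for $G$} if there is a one-form $\theta$ on $P$ with
$$\theta|_V=0,\qquad \theta(X)=G(v),\qquad \iota_Xd\theta=0.$$
The last equation reads $\theta([X,Y])=X\theta(Y)-Y(G(v))$. So for vertical fields $Z$ and $j\ge0$,
\begin{equation}\label{test}
\begin{gathered}
\theta(X)=G(v),\qquad \theta(\ad_X^jZ)=f_j(Z),\\
\text{where}\quad f_0(Z)=0,\quad f_{j+1}(Z)=Xf_j(Z)-(\ad_X^jZ)(G(v)).
\end{gathered}
\end{equation}
Let $Z$ run through a set of fields spanning $V$. Then \eqref{test} is a system of linear algebraic equations for $\theta$ at each point, and by (ii) it has at most one solution. If it is consistent everywhere, its solution is smooth and satisfies $\iota_Xd\theta=0$.

Thus extremality for $G$ is the vanishing of the $2n\times2n$ minors of the augmented matrix of \eqref{test}. This condition is linear in $G$, and it suffices to check it on a dense set. The equations with $j=1$ show that $\theta|_D=dG_v$, the fibre derivative of $G$ at $v$.

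\begin{prop}\label{cartan}
A metric $g$ is compatible with $P$ if and only if $P$ is extremal for its norm $F$.
\end{prop}
\begin{proof}
Let $\theta=p_i\,dx^i$ be any semibasic form with $\theta|_D=dF_v$. Viewed as a map $P\to T^*M$, it satisfies $H=\frac12$ and $\partial H/\partial p_i=v^i/F$. Differentiating the first identity gives
$$\iota_Xd\theta=(Xp_i)\,dx^i-v^i\,dp_i=\Bigl(Xp_i+F\,\frac{\partial H}{\partial x^i}\Bigr)dx^i .$$
So $\iota_Xd\theta$ vanishes along a path exactly when $\theta$ maps that path to a Hamiltonian orbit. This proves the ``if'' part.

Conversely, if a path projects to a normal geodesic, extend its Hamiltonian lift locally to a semibasic form with $\theta|_D=dF_v$. Then $\iota_Xd\theta=0$ along the path, so \eqref{test} holds along it by induction on $j$. Hence \eqref{test} is consistent at every point.
\end{proof}

\section{Multipliers and Metrizable Path Geometries}
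We now eliminate the unknown metric, beginning along a single path.

\begin{defn}
A \emph{multiplier} along $\gamma$ is a skew form $\w$ on $W_\gamma$ for which every $\Lambda(t)$ is isotropic. Its \emph{symbol} is the form $h$ on $\Lambda^1/\Lambda=D/v$ given by $h(z',w')=\w(z',w)$, for sections $z,w$ of $\Lambda$. The multiplier is \emph{positive} if $h$ is positive definite for all $t$.
\end{defn}

Differentiating $\w(z,w)=0$ shows that $h$ is well defined and symmetric. In terms of vectors on $P$,
\begin{equation}\label{symbol}
\w(Z,Y)=h(Zv,\rho_*Y)\qquad\text{for } Z\in V,\ \rho_*Y\in D.
\end{equation}
If $\theta$ is semibasic and $\theta|_D=dG_v$, then $d\theta$ satisfies \eqref{symbol} with $h=\Hess G$, the fibre Hessian at $v$. So when $P$ is extremal for $G$, the form $d\theta$ is a multiplier with symbol $\Hess G$ along every path. For $G=F$ it is positive.

\begin{prop}\label{spec}
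Let $\w$ be a positive multiplier along $\gamma$.
\begin{enumerate}
\item[(a)] $\w$ is nondegenerate, and $\Lambda(t)\cap\Lambda(t_0)=0$ for $t>t_0$ close to $t_0$.
\item[(b)] The multipliers along $\gamma$ are the forms $\w(A\cdot,\cdot)$, where $A$ ranges over the space $\A$ of $\w$-self-adjoint maps preserving every $\Lambda(t)$. The symbol of $\w(A\cdot,\cdot)$ is $h(A_t\cdot,\cdot)$, where $A_t$ is the map induced on $D/v$.
\item[(c)] Each $A\in\A$ is diagonalizable over $\R$ and has the same set of eigenvalues as $A_t$. The characteristic polynomial of $A_t$ does not depend on $t$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $K=\ker\w$, and take an interval on which $\dim K\cap\Lambda(t)$ is constant. A section $z$ of $K\cap\Lambda$ has $z'\in K$, so $h(z',z')=0$ and $z'\in\Lambda$. Thus $K\cap\Lambda(t)$ is constant, and it is zero by (iii). The symplectic space $W_\gamma/K$ then contains an isotropic $(n-1)$-plane, so $K=0$. Part (b) follows because $\Lambda(t)$ is Lagrangian.

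Take $t_0=0$ and a Lagrangian complement $C$ of $\Lambda(0)$. For small $t$, write $\Lambda(t)$ as the graph of $S(t):\Lambda(0)\to C$. The form $Q_t(x,y)=\w(S(t)x,y)$ is symmetric, $Q_0=0$, and $Q_t'(x,x)=h(z',z')\ge0$, where $z=x+S(t)x$. If $Q_t(x,x)=0$ for some $t>0$, then $S(s)x=0$ for $0\le s\le t$, and $x=0$ by (iii). So $Q_t$ is positive definite for small $t>0$, which proves (a).

By (a) we may take $C=\Lambda(t_1)$. Then $A\in\A$ preserves $\Lambda(0)$ and $C$ and commutes with $S(t)$. Hence $A|_{\Lambda(0)}$ is self-adjoint for the inner product $Q_t$, and $A|_C$ is conjugate to it. So $A$ is diagonalizable.

A spectral projector $E$ of $A$ lies in $\A$, and the projectors $E_t$ have constant rank by continuity. If that rank were zero, $E\Lambda(t)$ would be constant, hence zero by (iii), and then $E=0$ by (ii). This proves (c).
\end{proof}

By (a), the form $\theta$ of a compatible metric is a contact form. So $\theta:P\to U_g$ is a local diffeomorphism, and the paths make up an open set of geodesics.

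The next step is to linearize the problem. Fix a volume density on $D$. Together with $v$, it gives one on $D/v$. For positive forms $h$ on $D/v$ and $g$ on $D$, put
$$h^\sharp=(\det h)^{1/(m+1)}h^{-1}\in S^2(D/v),\qquad \tau_g=(\det g)^{1/(m+1)}g^{-1}\in S^2D.$$
Both maps are bijections of positive cones. Identifying $D/v$ with $v^\perp$, we have $\Hess F=F^{-1}g|_{v^\perp}$, whose determinant is $F^{-m-1}\det g$. Therefore
\begin{equation}\label{sharp}
(\Hess F)^\sharp=\tau_g \bmod v .
\end{equation}
Replacing a positive multiplier $\w$ by another one, $\w(A\cdot,\cdot)$, replaces $h^\sharp$ by
\begin{equation}\label{change}
(\det A_t)^{1/(m+1)}A_t^{-1}h^\sharp .
\end{equation}
By Proposition \ref{spec}, $\det A_t$ is constant, and $A\mapsto(\det A_t)^{1/(m+1)}A^{-1}$ is a bijection of the open cone of elements of $\A$ with positive eigenvalues. It follows that the curves $h^\sharp$ coming from positive multipliers are exactly the positive elements of the \emph{vector space} $\SSS_\gamma=\{A_th^\sharp:A\in\A\}$. They span $\SSS_\gamma$, which is therefore independent of $\w$. By (c), an element of $\SSS_\gamma$ is determined by its value at one time.

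These spaces can be found without integration. Consider the spans in $\bigwedge^2W$ of the derivatives of order at most $j$ of sections of $\bigwedge^2V$, for $j\le\operatorname{rank}\bigwedge^2W$. Let $P^\circ$ be the dense open set on which all their ranks are locally constant. There the flag stabilizes, and the annihilator $\HH\subset\bigwedge^2W^*$ of its last term is a $\nabla$-invariant subbundle. The multipliers along paths in $P^\circ$ are the parallel sections of $\HH$.

\begin{defn}
$P$ is \emph{definite} if each fibre of $\HH$ contains an element with positive definite symbol.
\end{defn}

Suppose $P$ is definite, and choose locally a smooth, positive, parallel section $\w$ of $\HH$. The map $\w(A\cdot,\cdot)\mapsto A_th^\sharp$ embeds $\HH$ as a subbundle $\SSS\subset S^2(D/v)$. It gives $\SSS$ a derivative $\nabla$ along paths whose parallel sections are the spaces $\SSS_\gamma$. The algebraic map $\w\mapsto h^\sharp$ is a diffeomorphism between the positive cones of $\HH$ and $\SSS$ that preserves parallel sections, so $\SSS$ and its derivative can be read off from that map. We obtain a canonical first-order \emph{linear} system for a section $\tau$ of $S^2D$ over $M$:
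\begin{equation}\label{lin}
\tau\bmod v\in\SSS,\qquad \nabla(\tau\bmod v)=0\qquad\text{on }P^\circ .
\end{equation}

A positive solution of \eqref{lin} supplies a multiplier along each path. We must show that these fit together into a closed form.

\begin{lem}\label{cubic}
Suppose $\gamma$ carries a positive multiplier. An alternating trilinear form $\Omega$ on $W_\gamma$ with $\Omega(\Lambda(t),\Lambda(t),\Lambda^1(t))=0$ for all $t$ is zero.
\end{lem}
\begin{proof}
We first recall the graded structure of the Jacobi curve from \cite{ZL}. Shrink $\gamma$ so that each $\Lambda^j$ has constant rank. Let $\Lambda^{-j}$ be the $\w$-orthogonal of $\Lambda^j$, and put $\gr_j=\Lambda^{j+1}/\Lambda^j$. Then $\w$ pairs $\gr_j$ perfectly with $\gr_{-1-j}$, and differentiation induces skew-adjoint maps $\delta:\gr_j\to\gr_{j+1}$. These are surjective for $j\ge-1$, hence injective for $j\le-1$. For $a\ge1$ and $0\ne z\in\gr_{-a}$,
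$$\w(\delta^{2a-1}z,z)=\pm h(\delta^az,\delta^az)\ne0 .$$
So $\delta^{2a-1}:\gr_{-a}\to\gr_{a-1}$ is an isomorphism. Consequently $\gr$ is a direct sum of strings $z,\delta z,\dots,\delta^{2a-1}z$, with $z\in\gr_{-a}$ and $\delta^{2a}z=0$.

Suppose $\Omega\neq0$. Let $w$ be the least value of $i+j+k$ such that $\Omega$ is nonzero on $\Lambda^{i+1}\times\Lambda^{j+1}\times\Lambda^{k+1}$ at some time. At that time $\Omega$ induces a nonzero form $\phi$ on triples in $\gr$ of total degree $w$. Differentiating the vanishing of $\Omega$ in total degree $w-1$ shows that $\phi$ is $\delta$-invariant.

Choose three strings on which $\phi\ne0$, with generators $z_1,z_2,z_3$ of degrees $-a,-b,-c$, where $a\ge b\ge c$. For $i+j+k=d:=w+a+b+c$, put $\phi_{i,j,k}=\phi(\delta^iz_1,\delta^jz_2,\delta^kz_3)$. Then:
\begin{enumerate}
\item[(A)] $\phi_{i+1,j,k}+\phi_{i,j+1,k}+\phi_{i,j,k+1}=0$;
\item[(B)] $\phi_{i,j,k}=0$ if $i\ge2a$, $j\ge2b$ or $k\ge2c$;
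\item[(C)] $\phi_{i,j,k}=0$ if $i\le a$, $j\le b$ and $k\le c$, with at most one equality.
\end{enumerate}
Put $f(i)=(-1)^i\phi_{i,d-i,0}$ for $0\le i\le d$. By (A), its forward differences are $\Delta^kf(i)=(-1)^i\phi_{i,d-k-i,k}$, so $f$ is not identically zero. By (B), $f$ is the restriction of a polynomial of degree less than $2c$, and it vanishes at the first $d+1-2b$ and the last $d+1-2a$ points. Set $s=a+b+c-2-d$. We reach a contradiction in each of three cases.

\emph{Case $s<0$.} The two counts add up to $2c-2-2s\ge2c$. So $f$ vanishes at all points or at $2c$ of them, and $f=0$.

\emph{Case $s\ge c$.} Here $d\le a+b-2$. Write $d=i+j$ with $0\le i<a$ and $0\le j<b$, taking $i,j\le c-1$ if $d\le2c-2$, and $i,j\ge c-1$ otherwise. By (C), $\Delta^kf(i)=0$ for $k\le\min(c,j)$, and $\Delta^kf(i-k)=0$ for $k\le\min(c,i)$. So $f$ vanishes from $i-\min(c,i)$ to $i+\min(c,j)$. This range contains all points or at least $2c$ of them, and again $f=0$.

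\emph{Case $0\le s<c$.} Put $e=c-1-s$. Then $u=\Delta^ef$ is a polynomial of degree less than $e+2s+2$, considered on $\{0,\dots,a+b-1\}$. By (C), $\Delta^ku(a)=\Delta^ku(a-1-k)=0$ for $0\le k\le s$. So $u$ vanishes on the block of $2s+2$ points from $a-1-s$ to $a+s$.

The sequence $f$ begins with $e+(a-b)$ zeros and ends with $e-(a-b)$ zeros. If a nonzero sequence begins with a zero, its difference is nonzero and has at least as many sign changes. If it also ends with a zero, the difference has at least one more. Hence $u$ is nonzero, vanishes at the first $a-b$ points, and changes sign at least $e-(a-b)$ times. The initial zeros are disjoint from the block, since $s<b$. Dividing $u$ by the linear factors of both groups of zeros does not alter its sign at the remaining integers, because the block has even length. So
$$\deg u\ge(a-b)+(2s+2)+e-(a-b)=e+2s+2,$$
a contradiction.
\end{proof}

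\noindent{\it Remark.} The last count is a discrete version of the argument of Atkinson and Sharma \cite{AS} for interpolation with even blocks of zeros. The statement about (A)--(C) is closely related to the weak Lefschetz results of \cite{CN}.

\begin{prop}\label{helm}
Let $G$ be a Lagrangian. Let $\w$ be a smooth two-form on an open subset of $P$, with $\iota_X\w=0$, which restricts along each path to a positive multiplier with symbol $\Hess G$. Then $\w$ is closed, and $P$ is locally extremal for $G+b$, where $b$ is a local section of $D^*$.
\end{prop}
\begin{proof}
The Lie derivative of $\w$ along $X$ vanishes, so $d\w$ defines a constant trilinear form on each $W_\gamma$. Choose a semibasic $\theta'$ with $\theta'|_D=dG_v$, and put $\eta=\w-d\theta'$. By \eqref{symbol}, $\eta(Z,Y)=0$ whenever $Z\in V$ and $\rho_*Y\in D$. Brackets with vertical fields preserve both $V$ and $\rho_*^{-1}D$. Hence $d\w(Z_1,Z_2,Y)=d\eta(Z_1,Z_2,Y)=0$ for such vectors, and $d\w=0$ by Lemma \ref{cubic}.

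Locally $\w=d\theta$. As $\w$ vanishes on the fibres of $\rho$, we can subtract an exact form to make $\theta$ semibasic. The vanishing of $\eta(Z,Y)$ now says that $b=(\theta-\theta')|_D$ is constant along the fibres. Thus $\theta(X)=G(v)+b(v)$ and $\iota_Xd\theta=0$.
\end{proof}

\begin{thm}\label{exist}
A path geometry $P$ on $(M,D)$ is metrizable if and only if
\begin{enumerate}
\item[1.] $P$ is definite;
\item[2.] the linear system \eqref{lin} has a positive definite solution $\tau_g$;
\item[3.] for one such solution, chosen arbitrarily, \eqref{test} is consistent with $G=F$.
\end{enumerate}
In that case $g\mapsto\tau_g$ is a bijection from the compatible metrics onto the positive definite solutions of \eqref{lin}.

If only condition 1 is assumed, then $\tau_g$ solves \eqref{lin} exactly when, near each point of $P^\circ$, the geometry is extremal for a Randers Lagrangian $F+b$, with $b$ a local section of $D^*$.
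\end{thm}
\begin{proof}
We begin with the last assertion. If $P$ is locally extremal for $F+b$, then $d\theta$ is a positive multiplier with symbol $\Hess F$, and \eqref{sharp} gives \eqref{lin}. Conversely, if $\tau_g$ solves \eqref{lin}, then $\tau_g\bmod v$ corresponds to a smooth parallel section of $\HH$ with symbol $\Hess F$, and Proposition \ref{helm} applies.

Together with Proposition \ref{cartan}, this shows that a compatible metric satisfies 1--3, and that 1--3 produce a compatible metric. It remains to prove that if some $g_0$ is compatible, then so is every $g$ for which $\tau_g$ solves \eqref{lin}.

Identify a small open set in $P^\circ$, on which $P$ is extremal for $F+b$, with an open subset of $U_{g_0}$ projecting onto $O\subset M$. Write \eqref{test} for $G=F+b$ on all of $U_{g_0}|_O$, using vertical fields with polynomial coefficients in the fibre variables. Its minors are real-analytic on each fibre and vanish on an open subset of it. The fibres are connected, so the minors vanish identically. Hence $P_{g_0}|_O$ is extremal for $F+b$.

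The involution $p\mapsto-p$ preserves $P_{g_0}$ and reverses $X$ and $v$. Pulling back $-\theta$ by it shows that $P_{g_0}|_O$ is also extremal for $F-b$, and so for $F$. Thus \eqref{test} is consistent for $F$ on $P^\circ$, and by density on $P$.
\end{proof}

Locally, condition 2 is a finite-dimensional problem.

\begin{prop}\label{finite}
Let $P$ be definite. Near each point of a dense open subset of $M$, the solutions of \eqref{lin} correspond to the parallel sections of a flat bundle of finite rank, obtained from \eqref{lin} by finitely many differentiations and linear-algebraic operations.
\end{prop}
\begin{proof}
Near $q\in\rho(P^\circ)$, choose a frame $e_1,\dots,e_m$ of $D$. By (i), there are $m+2$ local sections of $P^\circ$ whose directions $v_l$ are constant in this frame, any $m$ of them being independent. Extend $\nabla$ arbitrarily to $S^2(D/v)$, and restrict the second equation of \eqref{lin} to these sections. The resulting system on $M$ has principal symbol $\tau\mapsto(\xi(v_l)\,\tau\bmod v_l)_l$. If $\xi$ is a complex covector with $\xi|_D\ne0$, at least three of the $\xi(v_l)$ are nonzero. A quadratic form vanishing on three hyperplanes is zero, so the symbol is injective at $\xi$.

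The Taylor series of this system at $q$ defines a filtered module over the differential operators with coefficients in $\R[[x]]$. By the Nullstellensatz, each $\xi(e_a)$ lies in the radical of the annihilator of its graded module. Gabber's theorem \cite{G} states that this radical is closed under Poisson brackets. Since $D$ is bracket-generating, the radical contains every $\xi_i$. (Compare \cite{K}.) So at $q$ some prolongation expresses all derivatives of $\tau$ of some order $N\ge2$ through lower ones.

Take $q$ in the residual set where all prolongations, and their parts of order above any given bound, have locally constant rank. Then the same expression holds with smooth coefficients near $q$. The $(N-1)$-jet of a solution is therefore parallel for a linear connection, and \eqref{lin} imposes linear algebraic conditions on that jet. Adjoin the curvature conditions, and differentiate covariantly until the rank stabilizes. On a dense open set this leaves the required flat subbundle.
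\end{proof}

\section{Metrics with the Same Paths}
Let $g$ and $\bar g$ both be compatible with $P$, with forms $\theta$ and $\bar\theta$. We normalize $X$ by $g(v,v)=1$ and use $\theta$ to identify $P$ locally with $U_g$. Define a $g$-self-adjoint endomorphism $L$ of $D$ by $\tau_{\bar g}=L\tau_g$, that is,
$$\bar g=g(L^{-1}\cdot,\cdot)/\det L .$$
Let $L_v$ be the compression of $L$ to $v^\perp\cong D/v$. Then
\begin{equation}\label{char}
\det(L_v-t)=g(\operatorname{adj}(L-t)v,v).
\end{equation}
Put $r=(\det L_v)^{1/2}$ and $\psi=r\bar\theta$. Since $r^2=\det L\cdot g(L^{-1}v,v)$, we have
\begin{equation}\label{psiD}
\bar F(v)=r/\det L,\qquad \psi|_D=g(L^{-1}v,\cdot)=\theta\circ L^{-1}.
\end{equation}

Write $d\bar\theta=d\theta(A\cdot,\cdot)$ on $W$. By \eqref{sharp} and \eqref{change}, $L_v=(\det A_t)^{1/(m+1)}A_t^{-1}$, and so $A_t=(rL_v)^{-1}$. Proposition \ref{spec}(c) now shows that \emph{$r$ and the polynomial \eqref{char} are constant along paths}. For $D=TM$ these are the integrals of \cite{MT}.

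A point of $M$ is \emph{stable} if the number of distinct eigenvalues of $L$ is constant near it. Such points form a dense open set. On a small connected neighbourhood of one, let $\lambda_1,\dots,\lambda_l$ be the eigenvalues, $D_i$ the eigenbundles, $m_i$ their ranks, and $v_i$ the components of $v$. Regard $H_i=g(v_i,v_i)$ as a quadratic function on $T^*M$. Then \eqref{char} equals
\begin{equation}\label{J}
J(t)\prod_j(\lambda_j-t)^{m_j-1},\qquad J(t)=\sum_iH_i\prod_{j\ne i}(\lambda_j-t).
\end{equation}
If $m_i>1$, then $\lambda_i$ is a root of \eqref{char}, so it is constant along paths. By (i), $d\lambda_i$ vanishes on $D$, and hence $\lambda_i$ is constant. It follows that $J(t)$ is also constant along paths.

\begin{prop}\label{brackets}
For $i\ne j$, we have $d\lambda_i(D_j)=0$ and $[D_i,D_j]\subset D_i+D_j$.
\end{prop}
\begin{proof}
Evaluating $XJ(t)=0$ at $t=\lambda_i$ gives
\begin{equation}\label{XH}
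XH_i=\sum_{j\ne i}\frac{H_i\,X\lambda_j+H_j\,X\lambda_i}{\lambda_i-\lambda_j}.
\end{equation}
Both sides are homogeneous cubics in $p$, so this holds on the whole cotangent bundle, with $X$ the Hamiltonian field of $H$. Take an orthonormal eigenframe $e_a$ and put $u_a=p(e_a)$. The left side is $2\sum u_au_b\,p([e_b,e_a])$, summed over $e_a\in D_i$ and $e_b\notin D_i$.

The right side depends only on $p|_D$, so these brackets lie in $D$. Setting $p|_{D_i}=0$ gives $d\lambda_i(D_j)=0$. If $e_a,e_b,e_c$ lie in three different eigenbundles $D_i,D_j,D_k$, the coefficient of $u_au_bu_c$ gives
$$g([e_b,e_a],e_c)+g([e_c,e_a],e_b)=0 .$$
This relation is tensorial, and by symmetry it also holds for $\bar g$. That multiplies the two terms by the different factors $1/(\lambda_k\det L)$ and $1/(\lambda_j\det L)$. So both terms vanish.
\end{proof}

For a subbundle $E\subset D$, let $\Lie(E)$ be the module spanned by iterated brackets of its sections. The next proposition extends \eqref{psiD} to brackets of any length. It is the reason that the step of $D$ plays no role.

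\begin{prop}\label{key}
$\psi=\theta/\lambda_i$ on $\Lie(D_i)$.
\end{prop}
\begin{proof}
If $m_i=1$, then $\Lie(D_i)=D_i$ and this is \eqref{psiD}. Suppose $m_i>1$, so that $\lambda=\lambda_i$ is constant. By continuity we may work where $v_i\ne0$. Put $\zeta=\psi-\theta/\lambda$ and $c=1/(r\lambda)$, so that
$$d\zeta=r\,(d\bar\theta-c\,d\theta)+dr\wedge\bar\theta .$$
The vector fields $Y$ with $\iota_Y\zeta=0$ and $\iota_Yd\zeta=0$ form a module $\mathcal C$ that is closed under brackets. We claim that $\mathcal C$ projects onto $D_i$.

By \eqref{J}, the $c$-eigenspace of $A_t$ is $D_i\cap v^\perp$, of constant dimension. By Proposition \ref{spec}(c), the other eigenvalues of $A$ stay away from $c$ locally, so the spectral projector of $A$ for $c$ is smooth. Given a section $w$ of $D_i\cap v^\perp$ over $P$, apply this projector to a vertical field $Z_0$ with $Z_0v=w$. We obtain a vertical field $Z$ with $AZ=cZ$ and $Zv=w$. Put $Y=[X,Z]$, so that $\rho_*Y=-w$.

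The form $d\bar\theta-c\,d\theta$ is invariant under $X$ and has $Z$ in its kernel, so it also has $Y$ in its kernel. Since $g(L^{-1}v,w)=0$, we have $Zr=0$ and $\bar\theta(Y)=0$. Since $Xr=0$, we also have $Yr=0$. Finally, $\zeta$ and $\bar\theta$ are semibasic, and $\zeta$ vanishes on $D_i$. Hence $Z$ and $Y$ lie in $\mathcal C$, and so does $[Z,Y]$. Now
$$\rho_*[Z,Y]=-Zw\in D_i,\qquad g(-Zw,v)=g(w,w).$$
So the projections of the fields $Y$ and $[Z,Y]$ span $D_i$, which proves the claim.

Every section of $D_i$ on $M$ therefore has local lifts in $\mathcal C$. The same is then true of iterated brackets of such sections, and so $\zeta$ annihilates them.
\end{proof}

\begin{lem}\label{split}
Suppose that on an open set $D=\bigoplus E_i$, with $[E_i,E_j]\subset E_i+E_j$ for $i\neq j$. Suppose that for each $q$ there are endomorphisms $N_i$ of $\Lie(E_i)_q$, with pairwise disjoint spectra, such that $\psi=\theta\circ N_i$ on $\Lie(E_i)_q$ throughout $\rho^{-1}(q)$. Then $M$ is locally a product $\prod M_i$, and $E_i$ comes from a bracket-generating distribution on $M_i$.
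\end{lem}
\begin{proof}
The values of $\theta$ on $\rho^{-1}(q)$ span $T_q^*M$. So the kernel of the sum map $\bigoplus\Lie(E_i)_q\to T_qM$ is invariant under $\bigoplus N_i$. As the spectra are disjoint, this kernel is the sum of its intersections with the summands, and so it is zero.

By the Jacobi identity and induction on bracket length,
\begin{equation}\label{jac}
[E_j,\Lie(E_i)]\subset E_j+\Lie(E_i)\qquad(i\ne j).
\end{equation}
Hence $\sum_{i\in I}\Lie(E_i)=\Lie(\sum_{i\in I}E_i)$ for every index set $I$. In particular $T_qM=\bigoplus\Lie(E_i)_q$. The dimensions of the summands are lower semicontinuous and add up to $n$, so they are locally constant. All partial sums are integrable, and the Frobenius theorem gives a product with $TM_i=\Lie(E_i)$. A vector field coming from $M_i$ preserves $TM_j$, so by \eqref{jac} it preserves $E_j$. Thus $E_j$ comes from $M_j$.
\end{proof}

\begin{thm}\label{LCthm}
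Let $g$ and $\bar g$ be compatible with the same path geometry. Near any stable point, $(M,D)$ is a product $\prod_{i=1}^l(M_i,D_i)$, and
\begin{equation}\label{LCform}
g=\sum_i\chi_i\,g_i,\qquad \bar g=\frac1{\det L}\sum_i\frac{\chi_i}{\lambda_i}\,g_i,\qquad \chi_i=\prod_{j\ne i}|\lambda_i-\lambda_j| .
\end{equation}
Here $g_i$ is a sub-Riemannian metric on $(M_i,D_i)$, and $\lambda_i$ is a function on $M_i$ that is constant if $m_i>1$.
\end{thm}
\begin{proof}
Propositions \ref{brackets} and \ref{key} allow us to apply Lemma \ref{split} with $N_i=1/\lambda_i$. As $D_j$ is bracket-generating on $M_j$, the function $\lambda_i$ depends only on the coordinates $x_i$ of $M_i$. In product coordinates, $H_i$ involves only the momenta $p_i$, and
$$XH_i=\sum_{j\ne i}\bigl(v_j\cdot\partial_{x_j}H_i-v_i\cdot\partial_{x_i}H_j\bigr).$$
The terms of \eqref{XH} that are quadratic in $p_i$ and linear in $p_j$ give $v_j\cdot\partial_{x_j}\bigl((\lambda_i-\lambda_j)H_i\bigr)=0$. So $\chi_iH_i$ is independent of $x_j$ for all $j\ne i$, and it is the cometric of a metric $g_i$ on $D_i$.
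\end{proof}

After rescaling the $\lambda_i$ and $g_i$ by constants, \eqref{LCform} is the definition of a \emph{generalized Levi-Civita pair}. Such pairs have the same unparametrized geodesics \cite[Prop.~5.5]{JMZ}. Taking $P=P_g$ in Theorem \ref{LCthm} gives the converse, which is the conjecture of \cite{JMZ} (Conjecture 1.9 in \cite{SZ}).

We now drop stability. It turns out that eigenvalues can collide only inside a Riemannian factor, after which the pair splits much as in \cite{BM}.

\begin{thm}\label{warp}
Let $g$ be compatible with $P$. Another metric $\bar g$ is compatible with $P$ if and only if every point of $M$ has a neighbourhood $M_0\times M_1\times\dots\times M_k$ on which
\begin{gather*}
D=TM_0\oplus D_1\oplus\dots\oplus D_k,\qquad L=L_0\oplus\mu_1\oplus\dots\oplus\mu_k,\\
g=g_0+\sum_{i=1}^k|\det(L_0-\mu_i)|\,g_i .
\end{gather*}
Here $k\geq0$, the factor $M_0$ may be a point, and:
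\begin{enumerate}
\item[1.] for $i\geq1$, $(M_i,D_i,g_i)$ is a sub-Riemannian manifold with $D_i\ne TM_i$;
\item[2.] $g_0$ and $g_0(L_0^{-1}\cdot,\cdot)/\det L_0$ are Riemannian metrics on $M_0$ with the same unparametrized geodesics;
\item[3.] the $\mu_i$ are distinct positive constants, none of which is an eigenvalue of $L_0$ at any point.
\end{enumerate}
The numbers $\mu_i$, $\operatorname{rank}D_i$ and $\dim M_i$ are the same at all points of $M$.
\end{thm}
\begin{proof}
Suppose $\bar g$ is compatible. Moving $\theta$ by an element of the annihilator $D^\perp$ leaves $v$ fixed, and so leaves $\psi|_D$ fixed. Differentiating $\psi$ in these directions thus defines a smooth endomorphism of $\rho^*D^\perp$. Over a stable point, by Proposition \ref{key}, its characteristic polynomial is $\prod(t-1/\lambda_i)^{\dim M_i-m_i}$. This is locally constant, because $\dim M_i>m_i$ forces $m_i>1$. By density the polynomial is locally constant on $P$, and as $M$ is connected it is the same over all stable points. So the eigenvalues of the factors with $D_i\ne TM_i$ are global constants $\mu_1,\dots,\mu_k$, and the coranks of these factors are constant too.

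Fix one of them, $\mu=\mu_i$. Put $\kappa=\dim\ker(L-\mu)$ on $M$ and $\nu=\dim\ker(L_v-\mu)$ on $P$. Then $\nu\ge\kappa-1$, and $\nu$ is constant along paths. We will show that $\kappa$ is constant.

Over a stable point, \eqref{J} gives $\nu=\kappa-1$ wherever $v_i\ne0$. Suppose $v_i$ vanished along an arc. The arc would project to a single point of $M_i$. Choose a function $f$ on $M_i$ whose differential at that point is nonzero and annihilates $D_i$. Then $Xf=\sum_{e_a\in D_i}u_a\,e_a(f)$, and both factors in each term vanish along the arc, so $d(Xf)=0$ there. Thus $df$ defines a nonzero functional on $W_\gamma$ annihilating every $\Lambda(t)$, contrary to (ii). It follows that $\nu=\kappa-1$ everywhere over the stable set.

Now let $q\in M$ be arbitrary. By Proposition \ref{spec}(a), the paths issuing from $\rho^{-1}(q)$ sweep out a set with nonempty interior in $M$. So one of them, starting at $p$ say, reaches a stable point. Nearby paths reach nearby stable points, so $\nu$ has a constant value $\nu_0$ near $p$. Near $q$ we then have $\kappa\le\nu_0+1$, with equality at stable points. As $\kappa$ is upper semicontinuous, equality holds throughout. So $\kappa$ is constant on $M$.

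Therefore the $D_i=\ker(L-\mu_i)$ are smooth subbundles of $D$. Let $D_0$ be the orthogonal complement of their sum, and put $L_0=L|_{D_0}$. On the stable set $D_0$ is integrable, $[D_i,D_j]\subset D_i+D_j$ for $i\ne j$, and $\psi=\theta/\mu_i$ on $\Lie(D_i)$ for $i\ge1$. By continuity these statements hold everywhere. Lemma \ref{split}, with $N_0=L_0^{-1}$ and $N_i=1/\mu_i$, gives the product.

Near a stable point, \eqref{LCform} shows that $g|_{D_0}$ and $L_0$ come from $M_0$. It also shows that $g|_{D_i}/|\det(L_0-\mu_i)|$ comes from $M_i$, since $|\det(L_0-\mu_i)|$ is a constant multiple of $\chi_i$. For each eigenvalue $\lambda_j$ of $L_0$, absorb $\prod_i|\lambda_j-\mu_i|$ into the corresponding $g_j$. This puts $(g_0,L_0)$ in the form \eqref{LCform}, so condition 2 holds there. All these statements are closed differential conditions, so they hold everywhere.

Conversely, suppose the pair has the stated form. On a dense open set, the classical theorem \cite{LC} puts $(g_0,L_0)$ in the form \eqref{LCform}. Reversing the absorption does the same for $(g,L)$. By \cite[Prop.~5.5]{JMZ}, $\bar g$ is compatible with $P$ over this set. So \eqref{test} is consistent for $\bar F$ on a dense subset of $P$, and hence on $P$.
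\end{proof}

\begin{cor}
Let $g$ and $\bar g$ have the same unparametrized geodesics, or more generally be compatible with the same path geometry.
\begin{enumerate}
\item[(a)] If they are conformal, then $\bar g$ is a constant multiple of $g$.
\item[(b)] If there is one point near which $D$ is not a product of two distributions of positive rank, then $\bar g$ is a constant multiple of $g$ on all of $M$.
\item[(c)] If their arclengths are proportional along each path, then near every point $g$ is a product metric $\sum g_i$, and $\bar g=\sum c_ig_i$ with constants $c_i$.
\end{enumerate}
\end{cor}
\begin{proof}
In (a), $L$ has a single eigenvalue, of multiplicity $m>1$, and it is therefore constant. In (b), the decomposition of Theorem \ref{warp} at that point consists of $M_1$ alone, so $L=\mu_1$ everywhere. In (c), \eqref{psiD} shows that $\det L$ is constant. Near stable points $\det L=\prod\lambda_i(x_i)^{m_i}$, so each $\lambda_i$ is constant. By density the characteristic polynomial of $L$ is constant on $M$. Thus every point is stable, and Theorem \ref{LCthm} applies.
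\end{proof}

Parts (a) and (c) are the sub-Riemannian Weyl and Eisenhart theorems conjectured in \cite{JMZ}. Part (b) applies, for instance, to every distribution of rank two with $n\ge3$.

\section{Discussion}
Theorem \ref{exist} explains why two invariants beyond those of Fels are needed in dimension three. We use the coframes $(\sigma,\theta_0,\dots,\theta_3)$, the connection forms $\alpha,\beta$ and the terminology of \cite{ivey}. We claim that \emph{a contact path geometry is variational and definite with $W_2=0$ exactly when it is locally extremal for a Randers Lagrangian $F+b$}.

Suppose the invariant conditions hold. For a canonical coframe, $g=\sigma^2+\theta_1^2$ is a metric on $D$, and Fels' form $\w=\theta_0\wedge\theta_3-\theta_1\wedge\theta_2$ is a closed multiplier. Its symbol is $\theta_1^2=\Hess F$, so Proposition \ref{helm} applies.

Conversely, let $P$ be extremal for $F+b$, so that it is variational. By Proposition \ref{spec}, $d\theta$ is a multiple of Fels' closed form, and the factor is constant since both are closed of rank four. Choose a section of Fels' bundle with $\sigma(X)=F(v)=1$ and $\w=d\theta$. Then $3\alpha=2\beta$. If $Z$ is dual to $\theta_2$, then $w=Zv$ is a unit normal to $v$, and $\theta_1|_D=g(w,\cdot)$. Restricted to $D$, the structure equations give
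$$Z\theta_1=\tfrac12\alpha(Z)\theta_1-\sigma,\qquad Z\sigma=\alpha(Z)\sigma-T_4\theta_1 .$$
Evaluating the first on $w$ and the second on $v$ gives $\alpha(Z)=\sigma(w)=0$. Evaluating the second on $w$ then gives $T_4=-1$. Normalizing $T_2=0$ changes neither $\sigma|_D$ nor $\theta_1|_D$, and it yields a canonical coframe with $\sigma^2+\theta_1^2=g$. This is a well-defined metric on $D$, which by \cite{ivey} is equivalent to $W_2=0$.

The remaining condition $G_1=2W_0$ is condition 3 of Theorem \ref{exist}. By linearity it says that $P$ is extremal for $b$. The corresponding multiplier has zero symbol and so vanishes. Hence $G_1=2W_0$ holds exactly when $b$ is locally the restriction to $D$ of an exact form.

This supplies the examples requested at the end of the preprint version of \cite{ivey}. With contact form $dy-z\,dx$, take $g=dx^2+dz^2$ and $b=y\,dx$. The extremals of $F+b$ satisfy
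$$\frac{d^2}{dx^2}\Bigl(\frac{y''}{\sqrt{1+(y'')^2}}\Bigr)=-1 ,$$
while the geodesics of $g$ satisfy the same equation with right side $0$. So this equation has $W_2=0$ but is not metrizable.

In higher dimensions, Theorem \ref{exist} and Proposition \ref{finite} give a finite procedure rather than a closed list of scalar invariants. It would be useful to carry out the prolongation of \eqref{lin} explicitly for particular distributions, as \cite{BDE} does for surfaces.

\end{document}
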